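\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}

\newcommand{\A}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sm}{\mathrm{Sm}}
\renewcommand{\setminus}{\smallsetminus}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
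\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{Affine modifications and a motivic Kan-Thurston theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of characteristic zero, we show that every smooth variety is $\A^1$-weakly equivalent, after one simplicial suspension, to a smooth affine variety whose $\A^1$-homotopy type is a sheaf of sets.
More generally, every motivic space receives an acyclic map from an $\A^1$-invariant sheaf of sets.
The first construction uses affine modifications.
We also give an affine modification of an $\A^1$-contractible smooth affine $3$-fold, along a plane and with center a point, which is not even $\A^1$-connected.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Z\subset\D\subset\X$ be smooth varieties over an algebraically closed field $F$ of characteristic zero, where $\D$ is a divisor and $\Z\to\D$ is an $\A^1$-weak equivalence.
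Dubouloz, Pauli and {\O}stv{\ae}r proved that the affine modification $\widetilde{\X}(\D,\Z)\to\X$ becomes an $\A^1$-weak equivalence after one simplicial suspension \cite[Theorem 2.17]{DPO}.
With this technique they found many smooth affine varieties with $\A^1$-contractible suspension, and they left open whether the suspension can be removed.
Behind this lies a general problem.
How much of the $\A^1$-homotopy type of a smooth variety is determined by its suspension?

For a topological space, the suspension determines the number of components but says little about homotopy groups.
By the theorem of Kan and Thurston \cite{KT}, every connected space receives an acyclic map from a space of the form $K(\pi,1)$.
We prove a motivic version of this theorem.
It is stronger than its model, since the fundamental group can be removed too, and it holds within the class of smooth varieties.

\begin{defn}
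A map $\varphi$ of motivic spaces is \emph{acyclic} if the homotopy cofiber $C(\varphi)$ of $\varphi_+$ is $\A^1$-contractible.
A motivic space is \emph{$\A^1$-discrete} if it is $\A^1$-weakly equivalent to an $\A^1$-invariant Nisnevich sheaf of sets.
\end{defn}

An acyclic map becomes an $\A^1$-weak equivalence after one simplicial suspension.
Hence it induces isomorphisms on algebraic $K$-theory, motivic cohomology, Chow-Witt groups and $\A^1$-homology sheaves.
An $\A^1$-discrete space is equivalent to its sheaf $\pi_0^{\A^1}$, and $\pi_i^{\A^1}$ vanishes for all $i\geq1$ and all base points.

\begin{theorem}\label{thm:varieties}
For every smooth variety $\X$ there exist a smooth affine variety $\widetilde{\X}$ and a smooth surjection $\pi\colon\widetilde{\X}\to\X$ such that:
\begin{itemize}
\item[(1)] $\widetilde{\X}$ is $\A^1$-discrete,
\item[(2)] $\pi$ is acyclic, and so is its base change along any map $\Y\to\X$ from a smooth scheme.
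\end{itemize}
In particular, for any choice of base point:
\[
\Sigma_s\widetilde{\X}\sim_{\A^1}\Sigma_s\X.
\]
If $\X$ is affine of dimension $d$, one can take $\widetilde{\X}$ of dimension $3d$.
\end{theorem}

For instance, there are $\A^1$-discrete smooth affine varieties with the suspension of a projective space, of a Grassmannian, or of $\mathrm{SL}_n$.
Every cohomology theory that factors through one suspension takes all the values it takes on smooth varieties already on the $\A^1$-discrete ones.
The same phenomenon occurs for arbitrary motivic spaces.

\begin{theorem}\label{thm:spaces}
For every motivic space $\X$ there exist an $\A^1$-invariant Nisnevich sheaf of sets $\F(\X)$ and an acyclic map
\[
\F(\X)\to\X
\]
in the $\A^1$-homotopy category.
Both are functorial in the simplicial sheaf $\X$.
\end{theorem}

As a consequence, every motivic loop space is obtained from an $\A^1$-invariant sheaf of sets by a plus construction (Corollary \ref{cor:plus}).
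This applies to $\ZZ\times\mathrm{BGL}$ and to the motivic Eilenberg-MacLane spaces.

Our last result shows that the suspension in \cite[Theorem 2.17]{DPO} is necessary, even when $\Z$, $\D$ and $\X$ are all $\A^1$-contractible.
For integers $n,a,b\geq2$ with $a$ and $b$ coprime, consider the Koras-Russell $3$-fold of the first kind:
\begin{equation}\label{eq:KR}
\X(n,a,b):=\{x^nz=y^a+t^b+x\}\subset\A^4.
\end{equation}
It is $\A^1$-contractible by the theorem of Dubouloz-Fasel \cite{DF}, and its divisor $\D:=\{z=0\}$ is isomorphic to $\A^2$.

\begin{theorem}\label{thm:KR}
Suppose $1/n+1/a+1/b\leq1$.
Then the affine modification of $\X(n,a,b)$ along $\D$ with center any closed point of $\D$ is not $\A^1$-connected.
\end{theorem}

\begin{remark}
One cannot ask for a proper $\widetilde{\X}$ in Theorem \ref{thm:varieties}.
A smooth proper variety with $\mathbf{H}_0^{\A^1}=\ZZ$ is $\A^1$-connected by \cite{Asok}.
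If it is also $\A^1$-discrete then it is $\A^1$-contractible, so it cannot have the suspension of $\PP^1$.
\end{remark}

\begin{remark}
Our varieties $\widetilde{\X}$ still contain affine lines, confined to a proper closed subset.
We do not know whether $\widetilde{\X}$ can be chosen without any.
The results do not settle the Zariski cancellation problem in dimension three, which motivates \cite{DPO}; see \cite{ADWW} for its status.
\end{remark}

\subsection*{Relation to other works}
The statements are modelled on \cite{KT}.
The idea of taking fiber products with one fixed block, or of replacing every simplex by a block, comes from the hyperbolization of polyhedra due to Gromov and Davis-Januszkiewicz \cite{DJ}.
Our block is built from a tom Dieck-Petrie surface \cite{tDP}.
Such surfaces are $\A^1$-contractible after finitely many suspensions with $\PP^1$ by \cite[\S2.6]{DPO}.
We need the sharper statement that one simplicial suspension suffices, and we deduce it from \cite{DF}.
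Morphisms into these surfaces were studied by Kaliman and Makar-Limanov \cite{KML}.
The link between $\A^1$-connectedness and covering families of affine lines, used for Theorem \ref{thm:KR}, goes back to the characterization of $\A^2$ by Choudhury-Roy \cite{CR}.

\subsection*{Outline}
Section \ref{sec:background} collects the formal properties of acyclic maps and gives a criterion for $\A^1$-discreteness.
In Section \ref{sec:block} we show that a tom Dieck-Petrie surface $\HH$ is both acyclic and $\A^1$-discrete.
We then modify $\HH\times\A^1$ over $0$ and $1$, with centers at two different points of $\HH$.
The resulting $3$-fold $\T\to\A^1$ has acyclic fibers, but no affine line in $\T$ dominates $\A^1$.

The main results are proved in Section \ref{sec:main}.
For Theorem \ref{thm:varieties} we pull back a power of $\T$ along a Noether normalization.
For Theorem \ref{thm:spaces} we form a geometric realization in which $\HH$ plays the role of the unit interval.
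Theorem \ref{thm:KR} follows from a degree count.

We write $\Sm_F$ for the category of smooth separated $F$-schemes of finite type, and varieties are irreducible.
Sheaves are Nisnevich sheaves on $\Sm_F$.
Motivic spaces are simplicial sheaves, with the proper model structure of \cite{MV} whose cofibrations are the monomorphisms.

\section{Background on affine modifications and $\A^1$-homotopy theory}\label{sec:background}

\subsection{Affine modifications}
Let $\D$ be a smooth divisor in a smooth variety $\X$, and let $\Z\subset\D$ be a smooth closed subscheme.
The affine modification $\widetilde{\X}(\D,\Z)$ is the blow-up of $\X$ in $\Z$ with the proper transform of $\D$ removed \cite{KZ}.
It is smooth, affine over $\X$, and isomorphic to $\X$ over $\X\setminus\D$.
The scheme-theoretic preimage of $\D$ is an affine space bundle over $\Z$.

We use one special case.
For a closed point $h$ of a smooth variety $\Y$, the modification of $\Y\times\A^1$ along $\Y\times\{c\}$ with center $(h,c)$ is the deformation to the normal cone.
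It is smooth over $\A^1$, and its fiber over $c$ is the tangent space of $\Y$ at $h$.

\subsection{Acyclic maps}
Call a class of maps of motivic spaces \emph{admissible} if it contains the $\A^1$-weak equivalences and is closed under composition, under products with an arbitrary motivic space, and under homotopy colimits.
The $\A^1$-weak equivalences form such a class.

\begin{lemma}\label{lem:acyclic}
The acyclic maps form an admissible class.
If $\varphi$ is acyclic, then $\Sigma_s\varphi_+$ is an $\A^1$-weak equivalence, and so is $\Sigma_s\varphi$ when $\varphi$ is pointed.
\end{lemma}
\begin{proof}
For composable maps there is a cofiber sequence $C(\varphi)\to C(\psi\varphi)\to C(\psi)$.
Its second map is an $\A^1$-weak equivalence if $C(\varphi)\sim_{\A^1}\ast$.
We have $C(\mathrm{id}_{\Y}\times\varphi)\sim_{\A^1}\Y_+\wedge C(\varphi)$, and cofibers commute with homotopy colimits.
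Finally, $\Sigma_s\varphi_+$ is the second map in a cofiber sequence whose first term is $C(\varphi)$.
For pointed $\varphi$ the same holds for $\Sigma_s\varphi$, since $\varphi$ and $\varphi_+$ have the same cofiber.
\end{proof}

\subsection{$\A^1$-invariant sheaves of sets}
A sheaf of sets $\F$ is $\A^1$-invariant if $\F(U)\to\F(U\times\A^1)$ is bijective for all $U\in\Sm_F$.
It suffices to test irreducible $U$.
Such a sheaf is $\A^1$-local.
A smooth scheme is $\A^1$-rigid if the sheaf it represents is $\A^1$-invariant.
Smooth subschemes of tori are examples.

We say that a subsheaf $\mathcal{A}\subset\F$ is \emph{closed} if the following holds for every \'etale map $V\to U$ of smooth varieties: a section in $\F(U)$ belongs to $\mathcal{A}(U)$ whenever its restriction belongs to $\mathcal{A}(V)$.
Closed subschemes give closed subsheaves, since $V\to U$ is dominant and $U$ is reduced.
Preimages and finite intersections of closed subsheaves are closed.

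\begin{lemma}\label{lem:sections}
Let $U$ be a smooth variety.
\begin{itemize}
\item[(1)] Taking sections over $U$ commutes with coproducts, increasing unions, and finite unions of closed subsheaves.
Such finite unions are again closed.
\item[(2)] If $\mathcal{A}\subset\F$ is closed and $\mathcal{A}\to\mathcal{G}$ is any map of sheaves, then:
\[
(\F\amalg_{\mathcal{A}}\mathcal{G})(U)=\bigl(\F(U)\setminus\mathcal{A}(U)\bigr)\amalg\mathcal{G}(U).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Every Nisnevich cover of $U$ is refined by a finite cover $\{V_i\to U\}$ with irreducible members.
The schemes $V_i\times_UV_j$ are nonempty.
This proves (1) for coproducts and increasing unions.
A section of a finite union of closed subsheaves lies in one of them over some $V_i$, and hence over $U$.

The right hand side in (2) is the presheaf pushout.
Since $\mathcal{A}$ is closed, \'etale restriction preserves each of its two summands.
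Thus a compatible family on $\{V_i\}$ lies in a single summand, where it glues uniquely.
So sheafification does not change the sections over $U$.
\end{proof}

\begin{lemma}\label{lem:collapse}
Let $\E\subset\Y$ be a closed embedding of smooth schemes.
Let $\E\to\B$ be a map to an $\A^1$-rigid smooth scheme which is a trivial affine space bundle over each component of $\B$.
Suppose that for every field extension $L/F$, every nonconstant map $\A^1_L\to\Y$ factors through $\E$.
Set $\overline{\Y}:=\Y\amalg_{\E}\B$.
\begin{itemize}
\item[(1)] The sheaf $\overline{\Y}$ is $\A^1$-invariant.
\item[(2)] The map $\Y\to\overline{\Y}$ is an $\A^1$-weak equivalence, and so is its base change along any map of sheaves $\mathcal{G}\to\overline{\Y}$.
\end{itemize}
\end{lemma}
Here a map from $\A^1_L$ is called constant if it factors through $\Spec(L)$.
\begin{proof}
(1) Let $U$ be a smooth variety.
Suppose $U\times\A^1\to\Y$ does not factor through $\E$.
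Then its restriction to $\A^1_{F(U)}$ does not factor through $\E$, so this restriction is constant.
As $\Y$ is separated, the original map factors through $U$.
Since $\B(U\times\A^1)=\B(U)$, Lemma \ref{lem:sections}(2) gives the claim.

(2) Colimits of sheaves are stable under base change.
Hence $\mathcal{G}\times_{\overline{\Y}}\Y\to\mathcal{G}$ is the pushout of $\mathcal{G}\times_{\overline{\Y}}\E\to\mathcal{G}\times_{\overline{\Y}}\B$ along a monomorphism.
The latter map is a coproduct of projections with affine spaces as fibers.
We conclude by left properness.
\end{proof}

\section{An acyclic family over the affine line}\label{sec:block}

\subsection{A tom Dieck-Petrie surface}
Let $f:=u^4-v^5$ and $\Gamma:=\{f=0\}\subset\A^2_{u,v}$.
We consider the surface:
\begin{equation}\label{eq:H}
\HH:=\left\{\frac{(1+z\xi)^4-(1+z\eta)^5}{z}=1\right\}\subset\A^3_{\xi,\eta,z}.
\end{equation}
The functions $u:=1+z\xi$ and $v:=1+z\eta$ define a map $\beta\colon\HH\to\A^2$ with $f\circ\beta=z$.
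The fiber $\ell:=\{z=0\}$ is the affine line $\{4\xi-5\eta=1\}$, and $\beta$ restricts to an isomorphism $\HH\setminus\ell\cong\A^2\setminus\Gamma$.
The derivative of the equation \eqref{eq:H} with respect to $\xi$ is $4u^3$.
Therefore $(z,\eta)\colon\HH\to\A^2$ is \'etale near $\ell$, and $\HH$ is a smooth affine surface.

\begin{lemma}\label{lem:cusp}
The function $f$ induces an $\A^1$-weak equivalence:
\[
\A^2/(\A^2\setminus\Gamma)\to\A^1/\GG_m.
\]
\end{lemma}
\begin{proof}
The $3$-fold $\R:=\{x^2w=f(u,v)+x\}$ is isomorphic to $\X(2,4,5)$, so it is $\A^1$-contractible by \cite{DF}.
Thus $x\colon\R\to\A^1$ is an $\A^1$-weak equivalence.
Over $\GG_m$ it is a trivial $\A^2$-bundle.
Hence $x$ induces an $\A^1$-weak equivalence:
\begin{equation}\label{eq:xthom}
\R/(\R\setminus\{x=0\})\to\A^1/\GG_m.
\end{equation}

Let $\R^{\circ}\subset\R$ be the open neighborhood of $\{x=0\}$ on which $(xw-1)(2xw-1)$ is invertible.
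The projection $q\colon\R^{\circ}\to\A^3_{u,v,w}$ is \'etale.
Since $f=x(xw-1)$, the scheme $q^{-1}(\Gamma\times\A^1)$ equals $\{x=0\}$, and $q$ maps it isomorphically onto $\Gamma\times\A^1$.
Nisnevich excision gives:
\[
\R/(\R\setminus\{x=0\})\cong\R^{\circ}/(\R^{\circ}\setminus\{x=0\})\cong(\A^2\times\A^1)/((\A^2\setminus\Gamma)\times\A^1).
\]
Define $\iota\colon\A^2\to\R^{\circ}$ by $x=-f$ and $w=0$.
Then $q\circ\iota$ is the zero section.
So $\iota$ induces an $\A^1$-weak equivalence from $\A^2/(\A^2\setminus\Gamma)$ to the source of \eqref{eq:xthom}.
The lemma follows because $x\circ\iota=-f$.
\end{proof}

\begin{prop}\label{prop:Hacyclic}
The maps $\beta\colon\HH\to\A^2$, $u\colon\HH\to\A^1$ and $\HH\to\Spec(F)$ are acyclic.
\end{prop}
\begin{proof}
The map $(z,\eta)$ is \'etale near $\ell$ and sends $\ell$ isomorphically onto the axis $\{z=0\}$.
By excision and homotopy invariance, the composite
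\[
\HH/(\HH\setminus\ell)\overset{\overline{\beta}}{\to}\A^2/(\A^2\setminus\Gamma)\overset{f}{\to}\A^1/\GG_m
\]
is an $\A^1$-weak equivalence.
By Lemma \ref{lem:cusp}, so is $\overline{\beta}$.
Since $\beta$ is an isomorphism on the open complements, $C(\beta)$ is equivalent to the cofiber of $\overline{\beta}$, which is $\A^1$-contractible.
The other two maps are composites of $\beta$ with $\A^1$-weak equivalences.
\end{proof}

The next fact is known in much greater generality \cite{KML}.
For our exponents it has a short proof.

\begin{lemma}\label{lem:Hlines}
For every field extension $L/F$, every nonconstant map $\A^1_L\to\HH$ factors through $\ell$.
\end{lemma}
\begin{proof}
Suppose $\xi,\eta,z\in L[\tau]$ satisfy \eqref{eq:H} and $z\neq0$.
It suffices to show that $u$, $v$ and $z$ are constant.
We have $u^4-v^5=z$ and $u\equiv v\equiv1$ modulo $z$.
If $u$ or $v$ is zero, then $z$ is a unit and all three are constant.

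Otherwise $u$, $v$ and $z$ are nonzero and pairwise coprime.
The polynomials $\xi$ and $\eta$ are not both zero, so $\deg z\leq\max(\deg u,\deg v)$.
Set $M:=\max(4\deg u,5\deg v)$.
If $M>0$, the Mason-Stothers theorem gives
\[
M\leq\deg u+\deg v+\deg z-1\leq\tfrac34M-1,
\]
which is absurd.
So $M=0$.
\end{proof}

By Lemmas \ref{lem:collapse} and \ref{lem:Hlines}, the sheaf
\begin{equation}\label{eq:I}
\mathcal{I}:=\HH\amalg_{\ell}\Spec(F)
\end{equation}
is $\A^1$-invariant, and $\HH\to\mathcal{I}$ is an $\A^1$-weak equivalence.
Let $h_0,h_1\in\HH\setminus\ell$ be the points with $(u,v)=(0,1)$ and $(u,v)=(1,0)$, respectively.

\subsection{The modified cylinder}
Let $\T$ be the affine modification of $\HH\times\A^1_s$ along $\{s(s-1)=0\}$ with center $\{(h_0,0),(h_1,1)\}$.
This is a smooth affine $3$-fold, and $s\colon\T\to\A^1$ is smooth.
Over $\mathcal{V}:=\A^1\setminus\{0,1\}$ it is the product $\HH\times\mathcal{V}$.
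For $c\in\{0,1\}$ the fiber $\mathcal{P}_c:=s^{-1}(c)$ is an affine plane, and the projection $p\colon\T\to\HH$ contracts it to $h_c$.

\begin{prop}\label{prop:Tacyclic}
For every smooth scheme $\Y$ and every map $g\colon\Y\to\A^1$, the projection $\Y\times_{\A^1}\T\to\Y$ is acyclic.
\end{prop}
\begin{proof}
Let $\mathcal{C}$ be the cofiber of $\T_+\to\A^1_+$ in the pointed $\A^1$-homotopy category over the base scheme $\A^1$.
Write $i\colon\{0,1\}\to\A^1$ and $j\colon\mathcal{V}\to\A^1$ for the inclusions.
The gluing theorem \cite[Theorem 3.2.21]{MV} provides a cofiber sequence, with all functors derived:
\[
j_{\sharp}j^*\mathcal{C}\to\mathcal{C}\to i_*i^*\mathcal{C}.
\]
The object $j^*\mathcal{C}$ is the pullback to $\mathcal{V}$ of $C(\HH\to\Spec(F))$, so it is contractible by Proposition \ref{prop:Hacyclic}.
The object $i^*\mathcal{C}$ is contractible because $\mathcal{P}_0$ and $\mathcal{P}_1$ are affine planes.
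Thus $\mathcal{C}$ is contractible.

Let $r\colon\Y\to\Spec(F)$ be the structure map.
The functors $g^*$ and $r_{\sharp}$ preserve cofiber sequences.
On smooth schemes they are given by base change and by forgetting the base.
Therefore:
\[
C(\Y\times_{\A^1}\T\to\Y)\sim_{\A^1}r_{\sharp}g^*\mathcal{C}\sim_{\A^1}\ast.\qedhere
\]
\end{proof}

Since $h_0,h_1\notin\ell$, we have $p^{-1}(\ell)=\ell\times\mathcal{V}$.
So
\[
\E:=(\ell\times\mathcal{V})\amalg\mathcal{P}_0\amalg\mathcal{P}_1
\]
is a smooth closed subscheme of $\T$.
The function $s$ maps $\E$ to the $\A^1$-rigid scheme $\B:=\mathcal{V}\amalg\{0\}\amalg\{1\}$, and this map is a trivial affine space bundle over each component.

\begin{prop}\label{prop:Tlines}
For every field extension $L/F$, every nonconstant map $\gamma\colon\A^1_L\to\T$ factors through $\E$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:Hlines}, the map $p\circ\gamma$ is constant or factors through $\ell$.
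In both cases its image misses $h_c$ for some $c\in\{0,1\}$.
Then $\gamma$ misses $\mathcal{P}_c$, so $s\circ\gamma-c$ is a unit in $L[\tau]$.
Hence $s\circ\gamma$ is an element of $L$.
If it is $0$ or $1$, then $\gamma$ factors through $\mathcal{P}_0$ or $\mathcal{P}_1$.
If not, $\gamma$ maps to $\HH\times\mathcal{V}$ with constant second component.
Its first component is then nonconstant, and factors through $\ell$.
\end{proof}

Thus Lemma \ref{lem:collapse} applies to $\overline{\T}:=\T\amalg_{\E}\B$.
By construction $s$ factors as $\T\to\overline{\T}\to\A^1$.

\section{Unstable $\A^1$-homotopy types}\label{sec:main}

\subsection{Smooth varieties}
\begin{proof}[Proof of Theorem \ref{thm:varieties}]
By the Jouanolou-Thomason lemma \cite[Proposition 4.4]{Weibel}, there is a torsor over $\X$ under a vector bundle whose total space is affine.
Its projection to $\X$ is a smooth surjection, and an $\A^1$-weak equivalence after any base change.
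So we may assume that $\X$ is affine, say of dimension $d$.

Choose a finite map $g=(g_1,\dots,g_d)\colon\X\to\A^d$, and set:
\[
\widetilde{\X}:=\X\times_{\A^d}\T^d,
\qquad
\F:=\X\times_{\A^d}\overline{\T}{}^{\,d}.
\]
The projection $\pi\colon\widetilde{\X}\to\X$ is smooth, affine and surjective.
Its geometric fibers are products of $d$ surfaces, each isomorphic to $\HH$ or $\A^2$.
Thus $\widetilde{\X}$ is a smooth affine variety of dimension $3d$.

Let $\Y\to\X$ be a map from a smooth scheme.
The base change of $\pi$ to $\Y$ is a composite of $d$ maps, each a base change of $s\colon\T\to\A^1$ to a smooth scheme.
Proposition \ref{prop:Tacyclic} and Lemma \ref{lem:acyclic} give (2).

Likewise, $\widetilde{\X}\to\F$ is a composite of $d$ base changes of $\T\to\overline{\T}$.
It is an $\A^1$-weak equivalence by Lemma \ref{lem:collapse}(2).
To prove (1) it remains to show that $\F$ is $\A^1$-invariant.

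Let $U$ be a smooth variety.
A section of $\F$ over $U\times\A^1$ consists of a map $\varphi\colon U\times\A^1\to\X$ and sections $t_1,\dots,t_d$ of $\overline{\T}$ with $s(t_k)=g_k\circ\varphi$.
Each $t_k$ is pulled back from $U$ by Lemma \ref{lem:collapse}(1).
Hence $g\circ\varphi$ factors through $U$.
Since $g$ is finite, $\varphi$ maps $\A^1_{F(U)}$ into a finite $F(U)$-scheme, so it is constant there.
Thus $\varphi$ factors through $U$ as well.
\end{proof}

\subsection{Motivic spaces}
By an \emph{interval} we mean a motivic space $J$ together with a monomorphism $\{0\}\amalg\{1\}\to J$.
We use $\Delta^1$, $\A^1$ and their product with their usual end points.
We also use $\HH$ and the sheaf $\mathcal{I}$ of \eqref{eq:I}, with end points $h_0$ and $h_1$.
There are maps of intervals:
\begin{equation}\label{eq:intervals}
\mathcal{I}\leftarrow\HH\overset{u}{\to}\A^1\leftarrow\A^1\times\Delta^1\to\Delta^1.
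\end{equation}
The map $u$ is acyclic, and the other three are $\A^1$-weak equivalences.

For an interval $J$ and a finite set $A$, define the $J$-simplex with vertex set $A$ by:
\[
\sigma_J^A:=\bigcup_{i\in A}\{x_i=1\}\subset J^A.
\]
It is empty for $A=\emptyset$.
For $A'\subset A$, extension by zero identifies $\sigma_J^{A'}$ with the subsheaf of $\sigma_J^A$ on which $x_i=0$ for all $i\notin A'$.
Here we use that the end points are disjoint.
In particular $\sigma_J^{A'}\cap\sigma_J^{A''}=\sigma_J^{A'\cap A''}$.
Write $\sigma_J^n$ when $A=\{0,\dots,n\}$, and let $\partial\sigma_J^n$ be the union of the proper faces $\sigma_J^{A'}$.
The formula for intersections shows that this union is the colimit of the proper faces.

For a simplicial sheaf $\Y$, let $|\Y|_J$ be the coend of $\Y_n\times\sigma_J^n$ over the injective order-preserving maps.
It is the increasing union of its skeleta.
The $n$-skeleton is obtained from the previous one by pushout along the monomorphism:
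\begin{equation}\label{eq:cells}
\Y_n\times\partial\sigma_J^n\to\Y_n\times\sigma_J^n.
\end{equation}

\begin{lemma}\label{lem:realization}
If a map of intervals $J\to J'$ belongs to an admissible class, then so does $|\Y|_J\to|\Y|_{J'}$.
Moreover, there is a natural simplicial weak equivalence $|\Y|_{\Delta^1}\to\Y$.
\end{lemma}
\begin{proof}
The class contains all the powers $J^m\to(J')^m$.
A finite union of subsheaves is the homotopy colimit of their multiple intersections, as one checks on stalks.
The intersections of the subsheaves $\{x_i=1\}$ are powers of $J$.
Hence the class contains $\sigma_J^A\to\sigma_{J'}^A$.
By the same argument it contains $\partial\sigma_J^n\to\partial\sigma_{J'}^n$.
The pushouts along \eqref{eq:cells} and the union of the skeleta are homotopy colimits, so the first claim follows by induction on the skeleta.

The simplicial set $\sigma_{\Delta^1}^n$ is the nerve of the poset of nonempty subsets of $\{0,\dots,n\}$, that is, the barycentric subdivision of $\Delta^n$.
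So on stalks $|\Y|_{\Delta^1}$ is the subdivided fat realization of $\Y$.
The last vertex maps give the required weak equivalence.
\end{proof}

\begin{lemma}\label{lem:invariant}
If each $\Y_n$ is a coproduct of $\A^1$-rigid smooth schemes, then $|\Y|_{\mathcal{I}}$ is an $\A^1$-invariant sheaf of sets.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:sections}(2), the points $h_0$ and $h_1$ are closed subsheaves of $\mathcal{I}$.
Thus $\sigma_{\mathcal{I}}^n$ and $\partial\sigma_{\mathcal{I}}^n$ are finite unions of closed subsheaves of $\mathcal{I}^{n+1}$, each isomorphic to a power of $\mathcal{I}$.
By Lemma \ref{lem:sections}(1) they are closed and $\A^1$-invariant.
The same lemma shows that $\Y_n$ is $\A^1$-invariant.

It follows that \eqref{eq:cells} is the inclusion of a closed subsheaf when $J=\mathcal{I}$.
For every smooth variety $U$, Lemma \ref{lem:sections} now gives:
\[
|\Y|_{\mathcal{I}}(U)=\coprod_{n\geq0}\Y_n(U)\times\bigl(\sigma_{\mathcal{I}}^n(U)\setminus\partial\sigma_{\mathcal{I}}^n(U)\bigr).
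\]
Pullback to $U\times\A^1$ is bijective on every term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spaces}]
Every smooth scheme has a Zariski cover by subschemes of tori.
Indeed, embed an affine neighborhood of a closed point in an affine space so that no coordinate of the point vanishes, and remove the coordinate hyperplanes.
Thus every smooth scheme is covered by $\A^1$-rigid ones.
By the resolution lemma \cite[Lemma 2.1.16]{MV}, there is a functorial simplicial weak equivalence $\Y\to\X$ in which each $\Y_n$ is a coproduct of $\A^1$-rigid smooth schemes.

Set $\F(\X):=|\Y|_{\mathcal{I}}$.
This is an $\A^1$-invariant sheaf of sets by Lemma \ref{lem:invariant}.
Applying Lemma \ref{lem:realization} to \eqref{eq:intervals}, we obtain a natural zigzag
\begin{equation}\label{eq:zigzag}
\F(\X)\sim_{\A^1}|\Y|_{\HH}\longrightarrow|\Y|_{\A^1}\sim_{\A^1}|\Y|_{\Delta^1}\sim_{\A^1}\X
\end{equation}
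whose middle arrow is acyclic.
\end{proof}

Quillen's plus construction is a localization that contracts acyclic spaces.
By analogy, let $\X\mapsto\X^+$ be the left Bousfield localization of motivic spaces at the projections $U\times\HH\to U$ for $U\in\Sm_F$.

\begin{corollary}\label{cor:plus}
For every motivic space $\X$ we have $\F(\X)^+\sim_{\A^1}\X^+$.
If $\X$ is the simplicial loop space of a fibrant pointed motivic space, then:
\[
\X\sim_{\A^1}\F(\X)^+.
\]
\end{corollary}
\begin{proof}
The set of maps at which we localize is stable under products with smooth schemes.
So the local equivalences form an admissible class, and this class contains $u\colon\HH\to\A^1$.
By Lemma \ref{lem:realization} it contains the middle arrow of \eqref{eq:zigzag}.
A loop space is local, because $\Sigma_s(U\times\HH)_+\to\Sigma_sU_+$ is an $\A^1$-weak equivalence by Proposition \ref{prop:Hacyclic} and Lemma \ref{lem:acyclic}.
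\end{proof}

\subsection{Affine modifications of Koras-Russell $3$-folds}
\begin{proof}[Proof of Theorem \ref{thm:KR}]
Write $\pi\colon\widetilde{\X}\to\X:=\X(n,a,b)$ for the modification.
We first show that every dominant map $\varphi\colon U\times\A^1_{\tau}\to\widetilde{\X}$, with $U$ a smooth variety, factors through $U$.

Let $\omega$ be the residue $3$-form of the hypersurface \eqref{eq:KR}.
It vanishes nowhere on $\X$ and satisfies:
\begin{equation}\label{eq:omega}
x^n\omega=\pm dx\wedge dy\wedge dt,\quad
ay^{a-1}\omega=\pm dx\wedge dz\wedge dt,\quad
bt^{b-1}\omega=\pm dx\wedge dz\wedge dy.
\end{equation}
The divisor $\{z=0\}\subset\widetilde{\X}$ is reduced and is contracted by $\pi$.
Hence $\pi^*\omega$ is divisible by $z$.

Suppose $\varphi$ does not factor through $U$, and set $K:=F(U)$.
At the generic point the differential of $\varphi$ is surjective and does not annihilate $\partial_{\tau}$, as the characteristic is zero.
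So there are $F$-derivations $\delta_1,\delta_2$ of $K$, extended coefficientwise to $K[\tau]$, such that
\[
\lambda:=(\varphi^*\pi^*\omega)(\delta_1,\delta_2,\partial_{\tau})\in K[\tau]
\]
is nonzero.
View $x,y,z,t$ as nonzero polynomials in $K[\tau]$.
Since $z$ divides $\lambda$, we have $\deg\lambda\geq\deg z$.

Evaluate \eqref{eq:omega} on $(\delta_1,\delta_2,\partial_{\tau})$.
Each term of a Jacobian determinant on the right contains exactly one derivative with respect to $\tau$.
So the degree of the determinant is less than the sum of the degrees of the three functions involved.
With $N:=\deg x+\deg y+\deg t$, and using $\deg\lambda\geq\deg z$, we obtain:
\[
n\deg x\leq N-1,\qquad a\deg y\leq N-1,\qquad b\deg t\leq N-1.
\]
Thus $N\geq1$ and $N\leq(1/n+1/a+1/b)(N-1)\leq N-1$, a contradiction.

Now let $\mathcal{N}\subset\widetilde{\X}$ be the subsheaf whose sections over a smooth variety $U$ are the maps $U\to\widetilde{\X}$ that are not dominant.
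It is a closed subsheaf.
By Lemma \ref{lem:sections}(2), the sections of $\mathcal{Q}:=\widetilde{\X}\amalg_{\mathcal{N}}\Spec(F)$ over $U$ are the dominant maps together with one further point.
The first part of the proof shows that $\mathcal{Q}$ is $\A^1$-invariant.
Hence $\widetilde{\X}\to\mathcal{Q}$ factors through $\pi_0^{\A^1}(\widetilde{\X})$.
The identity of $\widetilde{\X}$ and a constant self-map have different images in $\mathcal{Q}(\widetilde{\X})$.
Therefore $\widetilde{\X}$ is not $\A^1$-connected.
\end{proof}

\end{document}
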